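\documentclass{article}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{ques}[thm]{Question}

\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\Zp}{\widehat{\Z}^{(p')}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PU}{PU}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\spe}{sp}

\begin{document}

\title{Bad Reduction of Covers and Abelian Subgroups of Profinite Completions}
\author{Claude}
\date{Autonomous unpublished manuscript}
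\maketitle

\section*{Introduction}

A word-hyperbolic group contains no copy of $\Z^2$, and one would like to see this in its finite quotients. Wilton and Zalesskii showed that this is possible for $3$-manifolds: a closed orientable aspherical $3$-manifold is hyperbolic if and only if the profinite completion of its fundamental group does not contain $\widehat\Z^2$ \cite[Thm.~A]{WZ}. More generally, if $\Gamma$ is torsion-free, hyperbolic and virtually compact special, then every finitely generated pro-$\ell$ subgroup of $\widehat\Gamma$ is free \cite[Thm.~F]{WZ}.

Let $F_\ell$ be the free pro-$\ell$ group of rank two. Among virtually compact special groups, Zalesskii characterized the hyperbolic ones by the absence of $\Z_\ell\times\Z_\ell$ in the completion, and those which are hyperbolic relative to virtually abelian subgroups by the absence of the groups $\Z_\ell\times F_\ell$ \cite[Thms.~1.1, 1.2]{Zal}. He also proved that finitely generated pro-$\ell$ subgroups of the congruence kernel of a standard arithmetic lattice in $\SO(n,1)$ are free \cite[Thm.~1.6]{Zal}. These results rest on hierarchies of special cube complexes, and they leave the following question open.

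\begin{ques}
Let $\Gamma$ be a residually finite hyperbolic group, for instance a cocompact lattice in a simple linear Lie group of rank one. Can $\widehat\Gamma$ contain $\Z_\ell\times\Z_\ell$, or even $\Z_\ell\times F_\ell$? If $\Gamma$ is an arithmetic lattice, can its congruence kernel contain such a group?
\end{ques}

Residual finiteness matters here: without it, the hyperbolic group announced in \cite{OAI}, combined with \cite{KW} and \cite{BO}, yields hyperbolic groups having the completion of any given finitely presented group. We know of no published residually finite example. Our first result answers all parts of the question. We write $\Zp=\prod_{\ell\neq p}\Z_\ell$.

\begin{thm}\label{ball}
There is a torsion-free cocompact arithmetic lattice $\Gamma\subset\PU(2,1)$ whose congruence kernel contains $\Z_\ell\times F_\ell$ for every prime $\ell$, and contains $\Zp\times\Zp$ for all but finitely many primes $p$.
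\end{thm}

The group $\Gamma$ is linear and hyperbolic; it is the fundamental group of a surface constructed by Hirzebruch \cite{Hir}. The underlying phenomenon is general: every modulus of a family of curves contributes one to the rank of an abelian subgroup.

By a \emph{family of hyperbolic curves} over $S$ we mean a smooth proper morphism $\overline C\to S$ whose geometric fibers are connected curves of genus $g$, together with a divisor $D\subset\overline C$ which is finite \'etale of degree $n$ over $S$, where $2g-2+n>0$. If $S$ is a connected complex variety, then its \'etale fundamental group $\pi_1(S)$, which is the profinite completion of the topological one, has an outer action on the \'etale fundamental group of a fiber of $\overline C\setminus D$. The \emph{variation} of finitely many such families is the dimension of the image of $S$ in the product of the corresponding coarse moduli spaces.

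\begin{thm}\label{main}
Let $S$ be a smooth connected complex variety, endowed with finitely many families of hyperbolic curves of variation $d$. Let $\Delta_1,\dots,\Delta_r$ be the \'etale fundamental groups of their fibers. For all but finitely many primes $p$, there is a closed subgroup $A\simeq(\Zp)^d$ of $\pi_1(S)$ such that:
\begin{enumerate}
\item the map $A\to\prod_i\Out(\Delta_i)$ is injective;
\item the outer action of $A$ on the maximal prime-to-$p$ quotient of each $\Delta_i$ is trivial.
\end{enumerate}
\end{thm}

The variety $S$ may be projective, so that there are no loops at infinity. In particular, the profinite completion of the fundamental group of every Kodaira fibration contains $\Z_\ell\times\Z_\ell$ for all $\ell$ (proposition \ref{poly}). Applied to moduli spaces, the theorem gives abelian subgroups of rank $3g-3+n$ in profinite mapping class groups which contain no power of a Dehn twist, and which in genus at most two are irreducible (theorem \ref{mcg}). In rank at least two, neither can happen in the discrete group \cite{BLM}.

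The subgroups come from characteristic $p$. It is classical that the tame inertia groups along a flag of subvarieties commute inside the absolute Galois group of a function field; see \cite{BT} for the role of such commuting elements in birational anabelian geometry. For a flag inside $S$, these groups die in $\pi_1(S)$. We take the flag inside a smooth reduction of $S$ modulo $p$ instead. The curves have good reduction along it, but their \'etale covers need not, and an inertia group survives in $\pi_1(S)$ as soon as one cover degenerates. The point is to arrange this at every step of the flag. We deduce it, by a purity argument, from Tamagawa's theorem that the fundamental group is not constant in a non-isotrivial family over $\overline{\mathbb F}_p$ \cite{TamFin}, which extends results of Raynaud \cite{Ray} and Pop--Sa\"idi \cite{PSa}.

For curves over $p$-adic fields, detecting vertical inertia through bad reduction of covers belongs to the theory of resolution of nonsingularities \cite{TamRNS,PSt,Lep,MT}. The closest statement to ours is in \cite[\S4]{Lep}: on a curve satisfying resolution of nonsingularities, the geometric decomposition group of a Berkovich point of type $3$ has a nontrivial pro-$\ell$ subquotient, and that of a point of type $2$ has a non-abelian one. These are the one-dimensional counterparts of the two factors of $\Z_\ell\times F_\ell$. The method gives nothing at the prime $p$ itself, and we do not decide whether the group $\widehat\Gamma$ of theorem \ref{ball} contains $\widehat\Z^2$.

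\section{Bad reduction of covers}

Subgroups of profinite groups are closed and homomorphisms are continuous. Base points are omitted, and $G_F$ is the absolute Galois group of a field $F$. We fix a prime $p$ and put $k=\overline{\mathbb F}_p$. A \emph{proper curve} over a scheme is a family of hyperbolic curves with $n=0$. If $C$ is a proper curve over a field, $\Delta(C)$ denotes its geometric fundamental group.

Let $O$ be a discrete valuation ring with fraction field $F$ and residue field $f$ of characteristic $p$. An extension of the valuation to $F^{\mathrm{sep}}$ defines the decomposition, inertia and wild inertia groups $D\supset I\supset P$. Here $P$ is a pro-$p$ group, $I/P\simeq\Zp$ and $D/I=G_f$. If $C$ is a proper curve over $O$, the specialization map
\[\spe:\Delta(C_F)\to\Delta(C_f)\]
is surjective \cite[Exp.~X, \S2]{SGA1}. It is compatible with the outer actions of $D$ on the source and of $G_f$ on the target.

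\begin{dfn}
The ring $O$ is \emph{critical} for $C$ if $\spe$ is not injective. If $C$ is a proper curve over a smooth $k$-variety $V$, a prime divisor of $V$ is critical for $C$ if its local ring is.
\end{dfn}

This property depends only on the strict henselization of $O$. We use the following result.

\begin{thm}[{Tamagawa, \cite[Thm.~0.3]{TamFin}}]\label{tam}
Let $C$ be a proper curve over $k[[t]]$ whose geometric generic fiber is not defined over $k$. Then $k[[t]]$ is critical for $C$.
\end{thm}

Theorem \ref{tam} concerns specialization to a closed point. We need specialization in codimension one, where the residue field is no longer algebraic over $\mathbb F_p$.

\begin{prop}\label{divisor}
Let $V$ be a smooth connected $k$-variety and let $C$ be a proper curve over $V$ whose moduli map is not constant. Then some prime divisor of $V$ is critical for $C$.
\end{prop}

\begin{proof}
Suppose that none is. Let $x\in V(k)$, let $R$ be the henselization of $\mathcal O_{V,x}$, let $F$ be its fraction field, and put $\Delta=\Delta(C_F)$. As $R$ is strictly henselian, $C_R$ has a section, which gives $\pi_1(C_F)=\Delta\rtimes G_F$.

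Let $O\subset F^{\mathrm{sep}}$ be a strict henselization of $R$ at a prime of height one. Let $F'$ be its fraction field and $I=G_{F'}$ the corresponding inertia group. Then $O$ is also a strict henselization of $V$ at a point of codimension one, so it is not critical. The homomorphism
\begin{equation}\label{proj}
\pi_1(C_{F'})=\Delta\rtimes I\longrightarrow\pi_1(C_O)
\end{equation}
restricts to $\spe$ on $\Delta$, and so is bijective on $\Delta$. It kills $I$, because the section extends over the simply connected scheme $\Spec O$. Hence $I$ acts trivially on $\Delta$, and (\ref{proj}) is the projection to $\Delta$.

By Zariski--Nagata purity for the regular simply connected scheme $\Spec R$, the groups $I$ topologically generate $G_F$. Thus $\pi_1(C_F)=\Delta\times G_F$. Let $Y\to C_F$ be the cover defined by the projection to a finite quotient of $\Delta$. By the description of (\ref{proj}), $Y_{F'}$ extends to a finite \'etale cover of $C_O$ for every $O$ as above. So the normalization of the regular scheme $C_R$ in $Y$ is \'etale in codimension one, and hence \'etale by purity. This shows that the projection $\pi_1(C_F)\to\Delta$ factors through $\pi_1(C_R)$. Therefore
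\begin{equation}\label{inj}
\Delta\longrightarrow\pi_1(C_R)=\Delta(C_x)
\end{equation}
is injective.

Now choose an irreducible curve in $V$ through $x$ on which the moduli map is not constant. One of its branches at $x$ gives a local homomorphism $R\to k[[t]]$. Let $y\in\Spec R$ be the image of the generic point. The map (\ref{inj}) is the composite of the surjective specialization maps $\Delta\to\Delta(C_y)$ and $\Delta(C_y)\to\Delta(C_x)$, so the second one is injective. The fundamental group of a proper curve is invariant under extensions of algebraically closed fields, so this second map is the specialization map of $C_{k[[t]]}$. This contradicts theorem \ref{tam}.
\end{proof}

The covers which degenerate may have degree divisible by $p$, but their degeneration is seen by the tame inertia. The arguments in the next proof are standard in the study of stable reduction of covers; compare \cite{TamRNS,PSt}.

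\begin{prop}\label{faithful}
Let $C$ be a proper curve over a discrete valuation ring $O$ of residue characteristic $p$ which is critical for $C$. Let $T\subset I$ be a subgroup mapping isomorphically onto $I/P$. Then $T\to\Out(\Delta(C_F))$ is injective.
\end{prop}

\begin{proof}
We may assume that $O$ is strictly henselian, so that $G_F=I$. Put $\Delta=\Delta(C_F)$. Choose a connected Galois \'etale cover $Y\to C_{F^{\mathrm{sep}}}$, with group $G$, which does not come from the special fiber. There is a finite separable extension $F'/F$, with valuation ring $O'$, over which the cover and the action of $G$ are defined and $Y$ has a stable model $\cY$. The group $G$ acts on $\cY$. It acts faithfully on the special fiber, since the automorphism scheme of a stable curve is unramified \cite[Thm.~1.11]{DMu}.

Suppose that $\cY$ is smooth. Then $\cY/G$ is smooth \cite[Prop.~10.3.48]{Liu}, so it equals $C_{O'}$ by uniqueness of the stable model. By faithfulness, the inertia group in $G$ of the generic point of the special fiber of $\cY$ is trivial. So $\cY\to C_{O'}$ is \'etale in codimension one, hence \'etale. This contradicts the choice of $Y$. Therefore the special fiber of $\cY$ is singular.

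If the dual graph of the geometric special fiber is a tree, it has two distinct leaves, and by stability these are smooth curves of positive genus. Let $m\neq p$ be a prime. Take a $\Z/m$-torsor over the geometric special fiber which is nontrivial on these two components and trivial on all others. The path joining the two leaves has $m$ lifts with the same endpoints, so the dual graph of the torsor contains a cycle. Since $O'$ is strictly henselian, the torsor lifts to $\cY$. Replacing $\cY$ by this lift if necessary, we obtain in all cases a geometrically connected finite \'etale cover $Y\to C_{F'}$, not necessarily Galois, with a stable model whose dual graph is not a tree.

The Jacobian $J$ of $Y$ then has semistable reduction of positive toric rank. By \cite[Exp.~IX]{SGA7}, for every $\ell\neq p$ an element $\sigma\in G_{F'}$ acts on the Tate module $T_\ell J$ as $1+t_\ell(\sigma)N$, where $t_\ell:G_{F'}\to\Z_\ell$ is the tame character, $N^2=0$ and $N\neq0$.

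Assume that $T\to\Out(\Delta)$ is not injective. Then its kernel contains a subgroup $U\simeq\Z_\ell$ for some $\ell\neq p$, and we may take $U\subset G_{F'}$. As $t_\ell$ is injective on $U$, the group $U$ acts faithfully on $T_\ell J$. On the other hand, lift $\sigma\in U$ to $\pi_1(Y)\subset\pi_1(C_F)$. The lift acts on $\Delta$ as conjugation by an element of $\Delta$, and this element must normalize $\Delta(Y)$. So the image of $U$ in $\GL(T_\ell J)$ lies in the image of the finite group $N_\Delta(\Delta(Y))/\Delta(Y)$. This is a contradiction.
\end{proof}

\section{Flags of critical divisors}

We shall use the profinite Schur--Zassenhaus theorem \cite[Thm.~2.3.15]{RZ} in the following form: a surjection of profinite groups with pro-$p$ kernel has a section over every subgroup of order prime to $p$.

\begin{lem}\label{lift}
Let $O$ be a discrete valuation ring containing $k$, and let $B\subset G_f$ be a subgroup of order prime to $p$. There is a homomorphism $\Zp\times B\to D$ which maps $\Zp$ into $I$ and isomorphically onto $I/P$, and whose restriction to $B$ is a section of $D\to G_f$.
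\end{lem}

\begin{proof}
Let $\varpi$ be a uniformizer and $F^h$ the henselization of $F$. The maximal tame extension of $F^h$ is the compositum of the maximal unramified extension and of $F^h(\varpi^{1/m}:p\nmid m)$. These two extensions are linearly disjoint, and both are Galois because $k\subset F$. So $D/P\simeq\Zp\times G_f$. Now take a section of $D\to D/P$ over $\Zp\times B$.
\end{proof}

\begin{dfn}
Finitely many families of hyperbolic curves over a variety are \emph{separating} if their joint moduli map has finite fibers.
\end{dfn}

This property passes to subvarieties, which allows an induction.

\begin{prop}\label{flag}
Let $V$ be a smooth connected $k$-variety of dimension $d$, and let $C_1,\dots,C_r$ be separating proper curves over $V$. For each $0\leq e\leq d$ there is a smooth connected locally closed subvariety $Z\subset V$ of codimension $e$ with the following property. For every subgroup $B\subset G_{k(Z)}$ of order prime to $p$, there is a homomorphism
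\[\iota:(\Zp)^e\times B\to G_{k(V)}\]
such that:
\begin{enumerate}
\item[(a)] the induced map $(\Zp)^e\to\prod_i\Out(\Delta(C_{i,k(V)}))$ is injective;
\item[(b)] the composite of $\iota$ with $G_{k(V)}\to\pi_1(V)$ is trivial on $(\Zp)^e$, and agrees on $B$, up to conjugation, with the natural map $G_{k(Z)}\to\pi_1(V)$.
\end{enumerate}
\end{prop}

\begin{proof}
We argue by induction on $e$. If $e=0$, take $Z=V$.

If $e\geq1$, then $d\geq1$, so one of the curves, say $C_1$, has a non-constant moduli map. By proposition \ref{divisor} there is a prime divisor which is critical for $C_1$. Let $O$ be its local ring and $V'$ its smooth locus. The induction hypothesis, applied to $V'$ and $e-1$, gives $Z\subset V'$ and, for each $B$, a homomorphism
\[\iota':(\Zp)^{e-1}\times B\to G_{k(V')}.\]
Its image $B'$ has order prime to $p$. Let $\iota_0:\Zp\times B'\to D\subset G_{k(V)}$ be given by lemma \ref{lift}, and put
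\[\iota(\tau,a,b)=\iota_0(\tau,\iota'(a,b)).\]

Suppose that $\iota(\tau,a,1)$ has trivial outer action on every $\Delta(C_{i,k(V)})$. The specialization maps are surjective and equivariant, so $\iota'(a,1)$ has trivial outer action on every $\Delta(C_{i,k(V')})$. Hence $a=1$ by induction, and then $\tau=1$ by proposition \ref{faithful} applied to $C_1$. This proves (a).

The map $D\to\pi_1(V)$ is the composite $D\to G_{k(V')}\to\pi_1(V')\to\pi_1(V)$. So (b) follows from the same property of $\iota'$.
\end{proof}

One more lifting step brings these subgroups to characteristic zero. Let $W$ be the ring of Witt vectors of $k$, let $K$ be its fraction field and let $\overline K$ be an algebraic closure of $K$.

\begin{prop}\label{mixed}
Let $\cS$ be a smooth separated $W$-scheme of finite type, whose two fibers are geometrically connected of dimension $d$. Let $C_1,\dots,C_r$ be proper curves over $\cS$ which are separating on $\cS_k$, and let $\Delta_i$ be the fundamental group of the geometric generic fiber of $C_i$. Let $e$, $Z$ and $B$ be as in proposition \ref{flag} for $V=\cS_k$. Then there is a homomorphism
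\[\iota:(\Zp)^e\times B\to\pi_1(\cS_{\overline K})\]
such that:
\begin{enumerate}
\item[(a)] the induced map $(\Zp)^e\to\prod_i\Out(\Delta_i)$ is injective;
\item[(b)] the composite of $\iota$ with $\pi_1(\cS_{\overline K})\to\pi_1(\cS)$ is trivial on $(\Zp)^e$, and agrees on $B$, up to conjugation, with the natural map $G_{k(Z)}\to\pi_1(\cS)$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $F$ be the function field of $\cS$, and let $D\subset G_F$ be a decomposition group of the divisor $\cS_k$. Put $D^g=D\cap G_{F\overline K}$. We claim that $D^g\to G_{k(V)}$ is surjective with pro-$p$ kernel.

For a finite extension $L/K$, the special fiber of $\cS_{O_L}$ is again $V$, so $D\cap G_{FL}$ surjects onto $G_{k(V)}$. Surjectivity for $D^g$ follows by compactness. An element of the kernel lies in $I$ and fixes all roots of the uniformizer $p$, so it lies in $P$. This proves the claim.

The image of the homomorphism of proposition \ref{flag} has order prime to $p$, so that homomorphism lifts to $D^g$. Let $\iota$ be the composite of the lift with $G_{F\overline K}\to\pi_1(\cS_{\overline K})$. Property (a) follows from the surjectivity and equivariance of specialization. Property (b) holds because $D\to\pi_1(\cS)$ is the composite $D\to G_{k(V)}\to\pi_1(V)\to\pi_1(\cS)$.
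\end{proof}

To apply this over $\C$, we remove the punctures and choose a model.

\begin{lem}\label{closed}
Let $S$ be a smooth connected complex variety with separating families of hyperbolic curves $(\overline C_i,D_i)$, $1\leq i\leq r$, whose fibers have fundamental groups $\Delta_i$. There are a connected finite \'etale cover $S'\to S$ and separating proper curves $Y_i$ over $S'$, whose fibers have fundamental groups $\Delta_i'$, such that the kernel of $\pi_1(S')\to\prod_i\Out(\Delta_i)$ has finite image in $\prod_i\Out(\Delta_i')$.
\end{lem}

\begin{proof}
Choose a finite quotient $G_i$ of $\Delta_i$ in which the loop around each puncture has order at least $4$. The corresponding branched cover of the fiber has genus at least $2$. Consider such $G_i$-covers of the fibers, endowed with a level $3$ structure on the covering curve. They have no automorphisms, and are parametrized by a finite \'etale cover of $S$. Let $S'$ be a connected component of the fiber product of these $r$ covers, and let $Y_i$ be the universal covering curves over $S'$.

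A fiber $Y$ of $Y_i$ determines the fiber of $(\overline C_i,D_i)$ up to finitely many choices, since the latter is the quotient of $Y$ by a subgroup of the finite group $\Aut(Y)$, marked by its branch locus. So the $Y_i$ are separating.

Let $\sigma\in\pi_1(S')$ have trivial image in $\Out(\Delta_i)$, and lift it to the fundamental group of the preimage of $\overline C_i\setminus D_i$ in $Y_i$. The lift acts on $\ker(\Delta_i\to G_i)$, and hence on its quotient $\Delta_i'$, as conjugation by an element of $\Delta_i$. So the image of $\sigma$ in $\Out(\Delta_i')$ lies in the image of $G_i$.
\end{proof}

\begin{lem}\label{model}
Let $S$ be a smooth connected complex variety, endowed with finitely many families of hyperbolic curves and finitely many morphisms to proper curves over $\C$. For all but finitely many $p$, there is an isomorphism $\overline K\simeq\C$ for which these data come from data of the same kind on a smooth separated $W$-scheme $\cS$ of finite type with nonempty geometrically connected fibers. One can require that:
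\begin{enumerate}
\item any product of the given morphisms and moduli maps which has finite fibers on $S$ has finite fibers on $\cS_k$;
\item the kernel of $\pi_1(S)\to\pi_1(\cS)$ has trivial outer action on the maximal prime-to-$p$ quotient of the fundamental group of the fiber of each family.
\end{enumerate}
\end{lem}

\begin{proof}
Spread out the data over a finitely generated subring $R\subset\C$. After localizing $R$, we may assume that $R$ is smooth over $\Z$, that the model of $S$ is smooth with nonempty geometrically connected fibers, and that the maps in (1) are quasi-finite over $R$.

For all but finitely many $p$ there is a point $R\to k$. Choose \'etale coordinates at this point, and lift their values to elements of $W$ which are algebraically independent over $\Q$. This is possible because each residue class of $W$ is uncountable. Hensel's lemma gives a homomorphism $R\to W$, which is injective by comparison of transcendence degrees. The fields $\overline K$ and $\C$ are algebraically closed and have the cardinality of the continuum, so they are isomorphic over $R$. Base change to $W$ gives $\cS$ and (1).

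Let $G$ be a finite group of order prime to $p$. For each family, the isomorphism classes of $G$-torsors on the punctured geometric fibers form a locally constant sheaf on $\cS$ \cite[Exp.~XIII, Cor.~2.9]{SGA1}. Taking for $G$ a characteristic quotient of the fundamental group of the fiber, we see that the kernel in (2) acts on $G$ by inner automorphisms. Passing to the limit over such $G$ gives (2).
\end{proof}

\begin{proof}[Proof of theorem \ref{main}]
Choose a smooth connected locally closed subvariety of $S$ of dimension $d$ on which the families are separating. Let $S'$ be the cover of this subvariety, and $Y_i$ the proper curves, given by lemma \ref{closed}. Apply lemma \ref{model} to $S'$, the $Y_i$ and the original families. Then proposition \ref{mixed}, with $e=d$ and $B=1$, gives a homomorphism
\[(\Zp)^d\to\pi_1(S')\]
whose composite with the map to $\prod_i\Out(\Delta_i')$ is injective. Since $(\Zp)^d$ is torsion-free, lemma \ref{closed} shows that its map to $\prod_i\Out(\Delta_i)$ is injective too. This last map factors through $\pi_1(S)$. So the image $A$ of $(\Zp)^d$ in $\pi_1(S)$ is isomorphic to $(\Zp)^d$ and satisfies (1). Property (2) follows from proposition \ref{mixed}(b) and lemma \ref{model}(2).
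\end{proof}

\section{Products of curves and a ball quotient}

If the flag is stopped at a curve, the last factor $\Zp$ can be exchanged for a free group.

\begin{prop}\label{product}
Let $S$ be a smooth connected complex variety with a dominant morphism $(f_1,\dots,f_d):S\to X_1\times\dots\times X_d$ to a product of $d\geq1$ proper curves. Let $E$ be a proper curve over $S$, with fiber $E_s$. For all but finitely many $p$ and every prime $\ell\neq p$, the group $\pi_1(S)$ has a subgroup $A\times B$ of each of the two forms
\[A\simeq(\Zp)^d,\ B=1\qquad\text{and}\qquad A\simeq(\Zp)^{d-1},\ B\simeq F_\ell,\]
such that $A\times B$ injects into $\prod_i\pi_1(X_i)$ and $A$ acts trivially on $H_1(E_s,\Z_q)$ for every prime $q\neq p$.
\end{prop}

\begin{proof}
The conclusion for a variety mapping to $S$ implies the conclusion for $S$. So we may assume that $S$ has dimension $d$ and that $(f_1,\dots,f_d)$ has finite fibers. Consider over $S$ the families $X_i\times S$, marked by the graph of $f_i$. They are separating, because $\Aut(X_i)$ is finite. The $i$-th family is pulled back from $X_i$, so its outer monodromy factors through $\pi_1(X_i)$.

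Replace $S$ by the cover given by lemma \ref{closed} for these $d$ families, and let $Y_i$ be the resulting proper curves. Apply lemma \ref{model} to the $Y_i$, to $E$ and to the $f_i$, and denote by $\cX_i$ the model of $X_i$. For any $e$ and $B$, proposition \ref{mixed} applied to the $Y_i$ gives $\iota:A\times B\to\pi_1(S)$, where $A=(\Zp)^e$. By lemma \ref{closed}, the torsion-free group $A$ acts faithfully on the marked families, so it injects into $\prod_i\pi_1(X_i)$. It acts trivially on $H_1(E_s,\Z_q)$ for $q\neq p$ by lemma \ref{model}(2). Taking $e=d$ and $B=1$ gives the first form.

Now take $e=d-1$, so that $Z$ is a curve. Some $f_j$ is not constant on $Z$, so $G_{k(Z)}$ has open image in $\pi_1(\cX_{j,k})=\pi_1(\cX_j)$. The maximal pro-$\ell$ quotient of this group is that of a surface group of genus at least $2$, so there is a surjection $\varphi:\pi_1(\cX_j)\to F_\ell$. The image of $G_{k(Z)}$ under $\varphi$ is open, hence free pro-$\ell$ of rank at least two. Lift two members of a basis to a Sylow pro-$\ell$ subgroup of $G_{k(Z)}$, and let $B$ be the subgroup which the lifts generate. Then $B\simeq F_\ell$, and $B$ injects into $\pi_1(\cX_j)$.

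Suppose that $\iota(a,b)$ has trivial image in $\prod_i\pi_1(X_i)$. By proposition \ref{mixed}(b), its image in $\pi_1(\cX_j)$ is conjugate to that of $b$. Hence $b=1$, and then $a=1$.
\end{proof}

We now recall the lattice. Let
\[U=\{(x,y)\in\C^2: xy(1-x)(1-y)(x-y)\neq0\}=M_{0,5},\]
and let $E\to U$ be the family of smooth plane quintics with affine equation
\[w^5=t(t-1)(t-x)(t-y).\]
The first homology $L$ of a fiber is a free $\Z[\zeta_5]$-module of rank $3$. The monodromy preserves a hermitian form $h$ on $L$, which has signature $(2,1)$ at one real place of $\Q(\sqrt5)$ and is definite at the other. This is the case of weights $(\frac25,\frac25,\frac25,\frac25,\frac25)$ in \cite{DMo}. The projective monodromy group $\Lambda\subset\PU(h)$ is a cocompact arithmetic lattice in $\PU(2,1)$. The period map identifies the quotient of the complex $2$-ball $\mathbb B$ by $\Lambda$ with the orbifold $\overline M_{0,5}$, with multiplicity $5$ along each of the ten boundary curves.

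Let $S\to U$ be the \'etale $(\Z/5)^5$-cover obtained by adjoining fifth roots of $x$, $y$, $1-x$, $1-y$ and $x-y$. The normalization $X$ of $\overline M_{0,5}$ in $S$ is Hirzebruch's surface. It is smooth, and $X=\Gamma\backslash\mathbb B$ for a torsion-free subgroup $\Gamma\subset\Lambda$ of index $5^5$ \cite{Hir,YY}. Thus $\pi_1(X)=\widehat\Gamma$.

The group $\PU(h)$ acts faithfully by conjugation on $\End_{\Z[\zeta_5]}(L)\otimes\Q$, so the congruence kernel of $\Gamma$ is
\[C(\Gamma)=\ker\big(\widehat\Gamma\to\GL(\End_{\Z[\zeta_5]}(L)\otimes\widehat\Z)\big).\]
In particular, an element of $\pi_1(S)$ which acts trivially on $L\otimes\widehat\Z$ maps into $C(\Gamma)$.

\begin{proof}[Proof of theorem \ref{ball}]
Let $\Phi$ be the Fermat quintic, which has genus $6$. The pairs $(x^{1/5},(1-x)^{1/5})$ and $(y^{1/5},(1-y)^{1/5})$ define a dominant morphism $S\to\Phi\times\Phi$. It extends to $X$, because $X$ is smooth and $\Phi$ embeds in an abelian variety. Let $A\times B\subset\pi_1(S)$ be one of the subgroups given by proposition \ref{product} for this morphism and for the pullback of $E$. It injects into $\pi_1(\Phi)^2$, and therefore into $\pi_1(X)=\widehat\Gamma$.

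The group $A$ acts trivially on $L\otimes\Z_q$ for $q\neq p$. Its image in $\GL(L\otimes\Z_p)$ is finite, since this group is virtually pro-$p$. So an open subgroup $A'$ of $A$ maps into $C(\Gamma)$. As $A'\simeq A$, the first form in proposition \ref{product} gives $\Zp\times\Zp\subset C(\Gamma)$.

Now fix $\ell$, choose a large prime $p\neq\ell$, and use the second form, so that $B\simeq F_\ell$. Let $N_1$ and $N_2$ be the kernels of the actions of $B$ on $L\otimes\Z_\ell$ and on $\prod_{q\neq\ell}L\otimes\Z_q$. We have $N_1\neq1$, because $B$ is not $\ell$-adic analytic. For $q\neq\ell$, the image of $B$ in $\GL(L\otimes\Z_q)=\GL_{12}(\Z_q)$ is a finite $\ell$-group. It is monomial over $\overline\Q_q$, so its derived length is bounded independently of $q$. As $B$ is not solvable, $N_2\neq1$.

If $N_1\cap N_2$ were trivial, then $N_1$ and $N_2$ would commute and the free pro-$\ell$ group $B$ would contain $\Z_\ell^2$. So $N_1\cap N_2$ is a nontrivial normal subgroup of $B$. Such a subgroup is free, and it is either open or not finitely generated \cite[\S8.6]{RZ}. In both cases it contains a subgroup $B'\simeq F_\ell$. The product of the pro-$\ell$ part of $A'$ with $B'$ is isomorphic to $\Z_\ell\times F_\ell$, and it injects into $C(\Gamma)$.
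\end{proof}

\section{Polycurves and mapping class groups}

A \emph{hyperbolic polycurve} of dimension $d$ is a complex variety $X$ with a tower $X=X_d\to\dots\to X_0=\Spec\C$ in which each $X_i$ is the complement $\overline X_i\setminus D_i$ of the divisor in a family of hyperbolic curves over $X_{i-1}$. Kodaira fibrations are projective examples with $d=2$. For polycurves, the rank given by theorem \ref{main} is optimal.

\begin{prop}\label{poly}
Let $X$ be a hyperbolic polycurve of dimension $d$ and let $\ell$ be a prime. The largest $r$ such that $\pi_1(X)$ contains $\Z_\ell^r$ is $d$.
\end{prop}

\begin{proof}
Over $X_i$, consider the family $\overline X_i\times_{X_{i-1}}X_i$, marked by the pullback of $D_i$ and by the diagonal. Its moduli map has finite fibers on each fiber of $X_i\to X_{i-1}$, because a hyperbolic curve has finitely many automorphisms. By induction on $d$, the pullbacks of these $d$ families to $X$ are separating. Theorem \ref{main}, for a large prime $p\neq\ell$, gives $\Z_\ell^d\subset\pi_1(X)$.

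Conversely, $\pi_1(X)$ is an iterated extension of $d$ profinite completions of free groups or hyperbolic surface groups \cite[\S2]{Hos}. In each of these, a finitely generated abelian pro-$\ell$ subgroup is procyclic, for instance by \cite[Thm.~F]{WZ}. Hence $r\leq d$.
\end{proof}

Together with \cite[Thm.~1.1]{Zal}, this shows that no hyperbolic virtually compact special group has the same finite quotients as the fundamental group of a Kodaira fibration.

Let $\pi$ be the fundamental group of a surface of genus $g$ with $n$ punctures, where $2g-2+n>0$, and let $\Gamma_{g,n}$ be its pure mapping class group. Put $d=3g-3+n$. Simple closed curves are assumed essential and non-peripheral. By \cite{BLM}, an abelian subgroup of $\Gamma_{g,n}$ has rank at most $d$, and one of rank at least two has a subgroup of finite index which fixes a simple closed curve. If its rank is $d\geq2$, it therefore contains a nontrivial power of a Dehn twist. Boggi showed that, in the image of $\widehat\Gamma_{g,n}$ in $\Out(\widehat\pi)$, the abelian subgroups spanned by powers of profinite Dehn twists can be described as in the discrete case \cite{Bog}. The next theorem shows that there are others, of a different nature.

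\begin{thm}\label{mcg}
Assume that $d\geq1$. For all but finitely many $p$, the group $\widehat\Gamma_{g,n}$ has a subgroup $A\simeq(\Zp)^d$ which injects into $\Out(\widehat\pi)$ and has the following properties.
\begin{enumerate}
\item No nontrivial element of $A$ is conjugate to a $\widehat\Z$-power of a Dehn twist.
\item If $g\leq2$, no open subgroup of $A$ is conjugate into the closure of the stabilizer of a simple closed curve.
\end{enumerate}
\end{thm}

\begin{proof}
Let $S$ be a connected scheme which is a finite \'etale cover of the moduli stack $\mathcal M_{g,n}$ over $\C$. Then $\pi_1(S)$ is open in $\widehat\Gamma_{g,n}$, and the universal curve over $S$ has variation $d$. Let $A$ be given by theorem \ref{main}. For every $\ell\neq p$, it has trivial image in $\Out(\pi^{(\ell)})$, where $\pi^{(\ell)}$ is the pro-$\ell$ completion of $\pi$.

Let $T$ be the Dehn twist about a simple closed curve $\gamma$. We claim that $T$ generates a copy of $\Z_\ell$ in $\Out(\pi^{(\ell)})$. It generates a pro-$\ell$ group, because it acts unipotently on $H_1(\pi,\mathbb F_\ell)$. For $m\neq0$, the map $T^m$ sends a simple loop which crosses $\gamma$ essentially to a loop which is not conjugate to it in $\pi$. These loops remain non-conjugate in $\pi^{(\ell)}$, since $\pi$ is conjugacy $\ell$-separable \cite{Par}. So the group is infinite, which proves the claim.

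Suppose that $1\neq a\in A$ is conjugate to $T^\lambda$, with $\lambda\in\widehat\Z$. Choose $\ell\neq p$ such that the $\ell$-component of $a$ is nontrivial. Then the $\ell$-component of $\lambda$ is nonzero, so $a$ has nontrivial image in $\Out(\pi^{(\ell)})$ by the claim. This contradiction proves (1).

Now let $g\leq2$. Then $\mathcal M_{g,n}$ has a finite \'etale cover which is a hyperbolic polycurve of dimension $d$. Indeed, the forgetful maps reduce this to $\mathcal M_{0,3}$, $\mathcal M_{1,1}$ and $\mathcal M_{2,0}$. The first is a point, the second is covered by a modular curve, and the third shares a finite \'etale cover with $M_{0,6}$. Moreover, connected finite \'etale covers of hyperbolic polycurves are hyperbolic polycurves \cite[\S2]{Hos}. By proposition \ref{poly}, $\widehat\Gamma_{g,n}$ therefore does not contain $\Z_\ell^{d+1}$.

Suppose that a conjugate $A'$ of an open subgroup of $A$ lies in the closure of the stabilizer of $\gamma$. Then $A'$ commutes with $T$. Fix $\ell\neq p$. The pro-$\ell$ part of $A'$ is isomorphic to $\Z_\ell^d$ and has trivial image in $\Out(\pi^{(\ell)})$. The pro-$\ell$ part of the procyclic group generated by $T$ is isomorphic to $\Z_\ell$ and injects into $\Out(\pi^{(\ell)})$. Together they generate a copy of $\Z_\ell^{d+1}$, which is impossible. This proves (2).
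\end{proof}

\end{document}
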